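\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem*{claim1}{Claim~1}
\newtheorem*{claim2}{Claim~2}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\cC{\mathcal{C}}
\def\cP{\mathcal{P}}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\cay}{Cay}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGaL}{P\Gamma L}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\supp}{supp}

\title{A solution of Maru\v{s}i\v{c}'s problem on Cayley numbers}
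\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
A positive integer $n$ is a Cayley number if every vertex-transitive graph on $n$ vertices is a Cayley graph. In 1983 Maru\v{s}i\v{c} asked for a determination of these numbers. The answer was known when $n$ is not square-free and when $n$ has at most three prime factors. We settle the problem for all $n$: a square-free number is a Cayley number if and only if it has no divisor in one of five explicit families. For such $n$ we show that every transitive $2$-closed permutation group of degree $n$ contains a regular subgroup.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and let $S=S^{-1}$ be a set of non-identity elements of $G$. The \emph{Cayley graph} $\cay(G,S)$ has vertex set $G$ and edges $\{g,sg\}$ with $g\in G$ and $s\in S$. A graph is a Cayley graph of $G$ precisely when its automorphism group has a regular subgroup isomorphic to $G$ \cite{Sab}. This leads to two basic questions about regular subgroups. The first is whether isomorphic ones are conjugate. By Babai's lemma \cite{B} this is the Cayley isomorphism problem. For square-free orders it was solved by Muzychuk \cite{M97} for cyclic groups, by Kov\'acs and Somlai \cite{KS} for dihedral groups, and by Dobson and Morris \cite{DoMo} for further families. The second question, which is the subject of this paper, is whether a regular subgroup exists at all.

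A positive integer $n$ is a \emph{Cayley number} if every vertex-transitive graph on $n$ vertices is a Cayley graph. Maru\v{s}i\v{c} \cite{Ma83} asked which numbers have this property. Taking disjoint copies of a connected graph shows that every multiple of a non-Cayley number is a non-Cayley number. McKay and Praeger, building on \cite{Ma85}, reduced the problem to square-free numbers.

\begin{thm}[\cite{MP1,MP2}]\label{thm:MP}
An integer that is not square-free is a Cayley number if and only if it is $12$, or the square or the cube of a prime.
\end{thm}

Products of two primes were settled in \cite{AP,MS,PX}, and products of three primes in \cite{MiP,GP,Se,HIP,IP}. Dobson and Spiga \cite{DS} proved that there are Cayley numbers with arbitrarily many prime factors. For an arbitrary number of prime factors, Li and Seress solved the vertex-primitive case. Let $\cP$ be the set of square-free orders of vertex-primitive graphs that are not Cayley graphs. This set is listed explicitly in \cite{LS05}, on the basis of the classification in \cite{LS03}; typical members are binomial coefficients and numbers of subspaces in finite geometries.

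Our main result states that imprimitive graphs contribute just four more families. Together with Theorem~\ref{thm:MP}, it determines all Cayley numbers.

\begin{thm}\label{thm:main}
A square-free positive integer is a Cayley number if and only if it has no divisor of any of the following types:
\begin{enumerate}[\rm (a)]
\item $pq$, where $p,q$ are primes and $q^2\mid p-1$;
\item $pqr$, where $p,q,r$ are primes, $r\mid q-1$ and $q\mid p-1$;
\item $r(q+1)$, where $q$ is a prime power and $r$ is an odd prime dividing $q-1$;
\item $rp(p-1)/2$, where $p\equiv 3\pmod 4$ is a prime and $r$ is an odd prime dividing $p+1$;
\item a member of $\cP$.
\end{enumerate}
\end{thm}

The proof also answers the question for digraphs.

\begin{cor}\label{cor:di}
If $n$ is a square-free Cayley number, then every vertex-transitive digraph on $n$ vertices, with or without colours on its arcs, is a Cayley digraph.
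\end{cor}

We follow the plan used for the conjugacy question by Muzychuk \cite{M99} and by Kov\'acs and Somlai \cite{KS}: first pass to a solvable group, and then study its normal Sylow subgroups. In their setting the given regular subgroup drives both steps. Here there is no such subgroup, and the group at hand may have no solvable transitive subgroup. We therefore repeatedly enlarge it inside its $2$-closure before shrinking it again. The classification of finite simple groups enters through the known results on primitive groups used in Section~\ref{sec:solv}.

Section~\ref{sec:closed} collects facts about $2$-closed groups and restates the sufficiency part of Theorem~\ref{thm:main} as Theorem~\ref{thm:v2}. Necessity is proved in Section~\ref{sec:graphs}. Section~\ref{sec:solv} contains the reduction to solvable groups, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:v2}.

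\subsection*{Notation}
All groups are finite and act on the right. Let $G$ act on $\Omega$.
\begin{itemize}
\item $G_x$ and $x^G$ are the stabiliser and the orbit of $x\in\Omega$, and $\Omega/G$ is the set of orbits.
\item $G^\Delta$ is the permutation group induced by $G$ on a set $\Delta$.
\item $\supp(G)$ is the set of points moved by $G$.
\item $\pi(n)$ is the set of prime divisors of $n$.
\item A positive integer is \emph{admissible} if it is square-free and has no divisor of the types (a)--(e). Divisors of admissible numbers are admissible.
\end{itemize}

\section{$2$-closed groups}\label{sec:closed}

The \emph{$2$-closure} $G^{(2)}$ of $G\le\sym(\Omega)$ consists of the permutations that agree on each pair of points with some element of $G$. It has the same orbits as $G$ and is normalised by the normaliser of $G$. The group $G$ is \emph{$2$-closed} if $G=G^{(2)}$. A $2$-closed group contains the $2$-closure of each of its subgroups. Automorphism groups of coloured digraphs are $2$-closed.

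In a transitive group of degree $n$, the orbit lengths of a subnormal subgroup divide $n$. So if $n$ is square-free, a non-trivial normal $p$-subgroup has all its orbits of length $p$ and is elementary abelian.

\begin{lem}\label{lem:solv}
A permutation group of square-free degree with a solvable transitive normal subgroup is solvable.
\end{lem}
\begin{proof}
A minimal normal subgroup inside the given one has orbits of some prime length $p$. The kernel of the action on these orbits embeds in a direct power of $\AGL(1,p)$. Apply induction to the action on the orbits.
\end{proof}

The next lemma is a standard device; compare \cite[Lemma~4.2]{KS} and the fixer systems in \cite{DoMo}. Let $Y\le\sym(\Omega)$ be transitive of square-free degree, and let $B$ be an abelian normal subgroup of $Y$. For a Sylow $p$-subgroup $B_p\ne1$ of $B$, call $x$ and $y$ equivalent if $(B_p)_x=(B_p)_y$. The classes are blocks for $Y$ and are unions of $B$-orbits. On each class $B_p$ induces a group of order $p$. We extend this group by the identity outside the class and call it a \emph{cell} of $B$.

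\begin{lem}\label{lem:cells}
The cells of $B$ lie in $Y^{(2)}$ and are permuted by $Y$. They generate their direct product, which contains $B$ and has the same orbits as $B$.
\end{lem}
\begin{proof}
If $x$ and $y$ are inequivalent, then $(B_p)_y$ is transitive on $x^{B_p}$. Hence the cells lie in $B_p^{(2)}$. On each $B$-orbit all cells act inside the abelian group induced by $B$, so they commute. The remaining assertions are clear.
\end{proof}

The following lemma will allow us to lift permutations through a solvable normal subgroup.

\begin{lem}\label{lem:indep}
Let $U$ be a perfect group acting on a set, and let $R\lhd U$ be solvable. Suppose that $x^U$ and $y^U$ have square-free lengths and that $\langle U_x,U_y\rangle R=U$. Then $R$ is transitive on $x^R\times y^R$.
\end{lem}
\begin{proof}
We use induction on $|R|$. Let $A\le R$ be a minimal normal subgroup of $U$; it is an elementary abelian $p$-group. By the induction hypothesis for $U/A$ acting on the $A$-orbits, it is enough to prove that $A$ is transitive on $x^A\times y^A$. The subgroups $A_x$ and $A_y$ have index $1$ or $p$ in $A$, so this can fail only if $A_x=A_y$ has index $p$.

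In that case $J=N_U(A_x)$ contains $U_x$ and $U_y$. Thus $|U:J|$ is square-free and $R$ is transitive on the cosets of $J$. As $U$ is perfect, Lemma~\ref{lem:solv} gives $J=U$, and then $U$ centralises $A/A_x$. Therefore $U_x$ is normal of index $p$ in $U_xA$. The transfer $U\to U_xA/U_x$ maps $a\in A$ to $a^eU_x$, where $e=|x^U|/p$ is prime to $p$. So the transfer is non-trivial, which is impossible for a perfect group.
\end{proof}

The sufficiency part of Theorem~\ref{thm:main} is a consequence of the following statement. Combined with the necessity part, it also gives Corollary~\ref{cor:di}.

\begin{thm}\label{thm:v2}
Every transitive $2$-closed group of admissible degree contains a regular subgroup.
\end{thm}

\section{Non-Cayley graphs}\label{sec:graphs}

In this section we prove the necessity part of Theorem~\ref{thm:main}. Numbers of type (e) are non-Cayley numbers by definition. For type (a) see \cite{FGW,AP}. Type (b), and the instances of (c) and (d) with at most three prime factors, occur in \cite{MS,MiP,HIP,IP}. We give direct proofs for these three types. The graphs used for (c) are Mathon's antipodal covers of complete graphs \cite[Section~12.5]{BCN}.

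Recall that a group of square-free order is metacyclic and has a Sylow tower, with the Sylow subgroup for the largest prime normal.

\begin{prop}\label{prop:nec}
Square-free numbers of the types {\rm (b)}, {\rm (c)} and {\rm (d)} are non-Cayley numbers.
\end{prop}
\begin{proof}
In each case we construct a vertex-transitive graph and assume that $G$ is a regular group of its automorphisms.

(b): Let $c\in\Z_p^*$ have order $q$ and let $a\in\Z_q^*$ have order $r$. The vertex set is $\Z_p\times\Z_q\times\Z_r$. Join $(x,i,j)$ to $(x,i+1,j)$ and $(x+c^i,i+1,j)$ by \emph{inner} edges, and to all vertices $(y,ai,j+1)$ by \emph{outer} edges. The maps sending $(x,i,j)$ to
\[
(x+1,i,j),\qquad (x,i,j+1),\qquad (c^{a^j}x,\,i+a^j,\,j)
\]
generate a transitive group of automorphisms. Call the sets with fixed $(i,j)$ \emph{blocks} and those with fixed $j$ \emph{layers}.

Put $\epsilon=1$ if $r=2$ and $\epsilon=2$ otherwise. Two vertices in the same block have at least $\epsilon p$ common neighbours. Two vertices in different blocks have at most $(\epsilon-1)p$ common neighbours reached by two outer edges, and at most $4$ others. As $p\ge7$, every automorphism permutes the blocks. Adjacent blocks are joined either completely, by outer edges, or by a $2p$-cycle of inner edges. Hence automorphisms also permute the layers.

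The two $2p$-cycles that meet the block $(i,j)$ define on it $p$-cycles with steps $\pm c^i$ and $\pm c^{i-1}$. Since $c^2\ne\pm1$, no automorphism reverses the cyclic order of the blocks in a layer. So on layer $j$ an automorphism acts as $i\mapsto i+t_j$ for some $t_j\in\Z_q$, and on each block of that layer it acts on $x$ by an affine map with multiplier $\pm c^{t_j}$.

Let $P$ and $Q=\langle g\rangle$ be Sylow subgroups of $G$ of orders $p$ and $q$. Both fix every layer, and $P$ acts on the blocks by translations. For $g$ the outer edges force $t_j=a^jt_0$, and $t_0\ne0$ because $g$ fixes no vertex. Since $c^{t_0}\ne\pm1$, the group $Q$ does not centralise $P$. But $G'$ centralises $P$ and lies in $PQ$, so $G/P$ is abelian. Thus, in the action on blocks, $g$ commutes with an element taking layer $0$ to layer $1$. This gives $t_1=t_0$, contradicting $a\ne1$.

(c): Let $\mu$ be the subgroup of index $r$ in $\F_q^*$; it contains $-1$. The vertices are the classes $\mu v$ of non-zero vectors $v\in\F_q^2$, and $\mu v$ is adjacent to $\mu w$ if $\det(v,w)\in\mu$. The group $\SL(2,q)$ is transitive on the vertices. These fall into $q+1$ fibres of size $r$, one for each $1$-dimensional subspace. Distinct vertices have no common neighbour if and only if they lie in the same fibre, so $G$ permutes the fibres. Identify each fibre with $\F_q^*/\mu\cong\Z_r$. Then any two fibres are joined by a perfect matching of the form $x\mapsto b-x$.

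The stabiliser $K$ of a fibre in $G$ is a Sylow $r$-subgroup. It fixes $|N_G(K):K|$ fibres, and this number is congruent to $2$ modulo $r$. Suppose that $K$ fixes three fibres. Then it commutes with the composite of the three matchings between them. This composite has the form $x\mapsto b-x$ and so has exactly one fixed point, which $K$ must fix. This is impossible, so $|N_G(K)|=2r$.

Hence $q+1$ is even and has an odd prime divisor $s$. A Hall $\{r,s\}$-subgroup of $G$ containing $K$ does not normalise $K$, so $r\mid s-1$. Therefore either our graph is not a Cayley graph, or $r(q+1)$ is a multiple of the number $2rs$ of type (b).

(d): The group $T=\PSL(2,p)$ has a dihedral subgroup $H$ of order $h=(p+1)/r$, and $H$ is semiregular on the projective line. Let $\Lambda$ be an $H$-orbit there. The function $f(g)=|\Lambda^g\cap\Lambda|$ is constant on each set $HgH\cup Hg^{-1}H$. Let $P$ and $P'$ be Sylow $p$-subgroups of $T$ whose fixed points lie inside and outside $\Lambda$, respectively. Then
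\[
\sum_{g\in P}f(g)=p+(h-1)^2\ne h^2=\sum_{g\in P'}f(g),
\]
because $r\ne2$. So $|D\cap P|\ne|D\cap P'|$ for some $D=HgH\cup Hg^{-1}H$. In particular, $D$ contains an element of order $p$. The group $\langle D\rangle\ge H$ then contains two Sylow $p$-subgroups and equals $T$.

Join the cosets $Ht$ and $Ht'$ if $t't^{-1}\in D$. This gives a connected vertex-transitive graph of order $rp(p-1)/2$ and valency at most $2h<p$. Its vertex stabilisers thus have order prime to $p$, and $P$ is a Sylow $p$-subgroup of its full automorphism group. As $G$ has a normal Sylow $p$-subgroup, the normaliser of $P$ is vertex-transitive. However, the vertex $Ht$ has exactly $|D\cap tPt^{-1}|$ neighbours in its own $P$-orbit, and this number depends on $t$.
\end{proof}

\section{Solvable transitive subgroups}\label{sec:solv}

This section is devoted to the following counterpart of \cite[Theorem~3.1]{KS}.

\begin{thm}\label{thm:solvable}
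Every transitive $2$-closed group of admissible degree contains a solvable transitive subgroup.
\end{thm}

We first determine the transitive actions of simple groups of admissible degree. The starting point is the classification of primitive groups with a regular subgroup of square-free order.

\begin{thm}[\cite{LS05}; see also \cite{LPS}]\label{thm:LS}
Let $L$ be a primitive group of square-free degree $k$ with non-abelian socle $T$. If $L$ contains a regular subgroup and is not $2$-transitive, then one of the following holds.
\begin{enumerate}[\rm (i)]
\item $k=p(p-1)/2$ for a prime $p\ge7$ with $p\equiv3\pmod4$, and $T$ is $A_p$ acting on $2$-subsets, or $\PSL(2,p)$, or the Mathieu group $M_p$ with $p\in\{11,23\}$.
\item $(T,k)=(\PSL(2,29),203)$ or $(\PSL(5,2),155)$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:uni}
The conclusion of Theorem~\ref{thm:LS} holds for every primitive group $L$ of admissible degree $k$ that has non-abelian socle $T$ and is not $2$-transitive.
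\end{lem}
\begin{proof}
Since $k$ is square-free, $T$ is simple by the O'Nan--Scott theorem. As $|L|$ is even, $L$ preserves a graph that is neither empty nor complete. Its automorphism group $L^*$ is primitive and not $2$-transitive, and it has a regular subgroup because $k\notin\cP$. So Theorem~\ref{thm:LS} applies to $L^*$, and $T$ lies in the socle $T^*$ of $L^*$.

Suppose that $T\ne T^*$. The largest prime divisor $p$ of $k$ divides $|T|$. By the known subgroups of the groups listed, either $T^*=M_{11}$ and $T=\PSL(2,11)$, or $T^*=A_p$. In the latter case $L\le S_p$, and $T$ is one of $\PSL(2,11)$, $M_{11}$, $M_{23}$, or is $\PSL(d,q)$ acting on the $p$ points of a projective space. The first three are listed in (i). In the last case $d=2$ would give $p\equiv1\pmod4$, while for $d\ge3$ the lines of the space make $L$ imprimitive on $2$-subsets.
\end{proof}

Every $k$ in Theorem~\ref{thm:LS} is odd and has prime divisors $p,q$ with $q\mid p-1$. So $2k$ has a divisor of type (b). Applying Lemma~\ref{lem:uni} to $A_l$ on $2$-subsets, we see that $l(l-1)$ is not admissible for $l\ge5$. In summary, none of the following numbers is admissible:
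\begin{equation}\label{eq:bad}
10,\ 15,\ 26,\ 35,\ 57,\ 66,\ 77;\qquad l(l-1)\ \ (l\ge5);\qquad 2k\ \ (k\text{ as in Theorem~\ref{thm:LS}}).
\end{equation}
Here $10$, $26$ and $57$ have type (a), and $15$ has type (c). For $35$, $66$ and $77$, apply Lemma~\ref{lem:uni} to $A_7$, $A_{12}$ and $M_{22}$.

For a non-abelian simple group $T$, call $k$ a \emph{primitive degree} of $T$ if $k$ is admissible and is the index of a maximal subgroup $K$. Write $[d]=(q^d-1)/(q-1)$. By Lemma~\ref{lem:uni} and the classification of $2$-transitive groups \cite[Section~7.7]{DM}, from which we discard the degrees divisible by $4$ or $15$, one of the following holds.
\begin{enumerate}[\rm (I)]
\item $(T,k)$ is as in Theorem~\ref{thm:LS}.
\item $T=A_k$ and $K\cong A_{k-1}$.
\item $T$ is $\PSL(2,q)$, $\Sz(q)$ or $\PSU(3,q)$, and $K$ is a Borel subgroup.
\item $(T,k)$ is $(\PSL(2,11),11)$, $(M_{11},11)$, $(M_{22},22)$ or $(M_{23},23)$.
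\item $T=\PSL(d,q)$ with $d\ge3$, $k=[d]$, and $K$ is the stabiliser of a point or a hyperplane.
\end{enumerate}
When reading off the primitive degrees of a given group, we take into account the isomorphisms $A_5\cong\PSL(2,4)\cong\PSL(2,5)$, $A_6\cong\PSL(2,9)$, $\PSL(3,2)\cong\PSL(2,7)$ and $A_8\cong\PSL(4,2)$.

\begin{cor}\label{cor:coprime}
If a non-abelian simple group has proper subgroups of indices $a$ and $b$, then $ab$ is not admissible.
\end{cor}
\begin{proof}
Otherwise the group has two coprime primitive degrees with admissible product. By (I)--(V) and \eqref{eq:bad}, the only coprime pair of primitive degrees is $5,6$ for $A_5$, and $30$ is not admissible.
\end{proof}

\begin{prop}\label{prop:simple}
Let $T$ be a non-abelian simple group and let $H<T$ have admissible index $m$. Then one of the following holds.
\begin{enumerate}
\item[\rm (F)] $T=HN_T(P)$ for a Sylow subgroup $P\ne1$ of $T$.
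\item[\rm (W)] There is a maximal subgroup $K\ge H$ such that $H$ is transitive on the cosets of $H$ outside $K$. Moreover, the $\aut(T)$-conjugates of $H$ form one $T$-class, or they form two and $2m$ is not admissible.
\item[\rm (D)] $T=\PSL(d,q)$ with $d\ge3$, and the action on the cosets of $H$ is the action on the non-zero vectors, or the non-zero linear forms, of $\F_q^d$ modulo a subgroup of $\F_q^*$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $K\ge H$ be maximal, $k=|T:K|$ and $f=|K:H|$. Then $m=kf$ and $\gcd(k,f)=1$. Let $\Phi$ be the set of the $f$ cosets of $H$ in $K$. We go through (I)--(V), using \eqref{eq:bad} throughout. Note that if a quasisimple normal subgroup of $K$ acts non-trivially on $\Phi$, then $f$ is divisible by a primitive degree of its simple quotient.

\smallskip
\emph{Case} (I). Here $f$ is odd, and we show that $f=1$. Let $p$ be the largest prime divisor of $k$, and suppose that $s$ is a prime divisor of $f$.

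If $T=A_p$, then $K\cong S_{p-2}$, and $f$ is divisible by an odd primitive degree of $A_{p-2}$. As $p-2\equiv1\pmod4$, this degree is $p-2$. So $\binom p3$ divides $m$, contrary to Lemma~\ref{lem:uni} for $A_p$ on $3$-subsets. If $T=\PSL(2,p)$ with $|K|=p+1$, then $sk$ has type (d). In the remaining four cases, the table shows for each possible $s$ either the type of $sk$ or an inadmissible divisor of $sk$.
\[
\begin{array}{c|c|c|c|c|c}
T&k&|K|&s=3&s=5&s=7\\ \hline
M_{11}&55&144&15&&\\
M_{23}&253&40320&\text{(d)}&\text{(b)}&77\\
\PSL(2,29)&203&60&\text{(b)}&35&\\
\PSL(5,2)&155&64512&15&&35
\end{array}
\]
Thus $H=K$. Let $P$ be a Sylow $p$-subgroup of $T$. If $T=A_p$, then $N_T(P)$ is transitive on $2$-subsets, since $-1$ is not a square modulo $p$. Otherwise $k$ divides $|N_T(P)|$ and is prime to $|K|$. So (F) holds.

\smallskip
\emph{Case} (II). If $k=5$ and $f>1$, then $10$ or $15$ divides $m$. If $k\ge6$ and $f>1$, then $f$ is divisible by a primitive degree of $A_{k-1}$. This cannot be $k-1$. The other possibilities are $\binom{k-1}2$ with $4\mid k$, and $6$ with $k=6$; in both, $m$ is not square-free. So $f=1$ and (W) holds. (Two classes occur only for $k=6$.)

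\smallskip
\emph{Case} (III). Write $K=Q\rtimes C$, where $Q$ is a Sylow subgroup for the characteristic $p$ and $C$ is cyclic. Then $k=u+1$ with $u=|Q|$. A common prime divisor $s$ of $f$ and $|C|$ divides $q-1$, and hence $u-1$; for $\PSU(3,q)$ we use here that $q+1$ divides $k$. Also $s$ is odd, because either $k$ is even or $|C|$ is odd. Then $sk$ has type (c), which is impossible.

So $f\in\{1,p\}$. If $f=p$, then $K^\Phi\le\AGL(1,p)$, and $Q$ has a $K$-invariant subgroup of index $p$. The Frattini quotient of $Q$ is a chief factor of $K$ of order $q$, $q$ or $q^2$, respectively. Hence $T=\PSL(2,p)$ and $m=p(p+1)$, which is not admissible. So $f=1$ and (W) holds.

\smallskip
\emph{Case} (IV). For $\PSL(2,11)$ we have $K\cong A_5$. As $66$, $10$ and $15$ are excluded, $f\in\{1,5\}$, and (F) holds with $|P|=11$. For $M_{22}$ and $M_{23}$ the group $K$ is $\PSL(3,4)$ or $M_{22}$, whose only primitive degree is $k-1$. So $f=1$ and (W) holds. For $M_{11}$ we have $K\cong A_6.2$. The subgroup $A_6$ acts trivially on $\Phi$, since $66$ is excluded, and so $f\le2$. The action of $M_{11}$ on the cosets of $A_6$ has subdegrees $1,1,20$ \cite{Atlas}. Thus (W) holds for both values of $f$.

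\smallskip
\emph{Case} (V). By duality we may assume that $K$ fixes a point. We let $\SL(d,q)$ act in place of $T$, so that $K=R\rtimes\GL(d-1,q)$ with $R\cong\F_q^{d-1}$. Let $p$ be the characteristic. If $R\rtimes\SL(d-1,q)$ acts trivially on $\Phi$, then (D) holds, so assume that it does not. We shall show that (F) holds or that we are in the following situation.
\begin{itemize}
\item[$(*)$] $d=3$, $q=p$, $3\nmid p-1$, and $2m$ is not admissible. The group $K$ acts on $\Phi$ through $\PGL(2,p)$, and a Borel subgroup of $\PGL(2,p)$ is transitive on $\Phi$.
\end{itemize}

Let $(d,q)=(3,2)$. As $42$ has type (b), $m\in\{7,14,21\}$. If $m\ne14$, then (F) holds with $|P|=7$. If $m=14$, then $R\le H\cong A_4$ and $(*)$ holds. From now on let $(d,q)\ne(3,2)$.

We claim that $[d-1]\nmid f$. Suppose otherwise. If $d=3$, then the number $k(q+1)$ of flags divides $m$. This contradicts Lemma~\ref{lem:uni}, since $\aut(T)$ is primitive on flags. If $d\ge4$, then $T$ is primitive on lines, and their number $[d][d-1]/(q+1)$ divides $m$. Lemma~\ref{lem:uni} gives $(d,q)=(5,2)$, but $[4]=15$ is not admissible. This proves the claim.

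If $R\not\le H$, then $R\cap H$ has index $p$ in $R$. It contains a unique $\F_q$-hyperplane of $R$, which is fixed by $H$, and so $[d-1]\mid f$. Therefore $R$ acts trivially on $\Phi$, and $\SL(d-1,q)$ acts non-trivially. If $(d,q)=(3,3)$, then $k=13$, so $f$ is odd. Hence $f=3$ and $(*)$ holds.

Otherwise $\SL(d-1,q)$ is quasisimple, and $f$ is divisible by a primitive degree $f_0\ne[d-1]$ of $\PSL(d-1,q)$. For $d\ge4$, in view of $k\ne15$, this requires $(d,q)=(6,2)$, where $k=63$ is not square-free. So $d=3$. For $q=4,7,9,11$ the number $kf_0$ is divisible by $9,57,26,77$, respectively. What remains is $q=p$ with
\[
(p,f_0)=(5,5),\qquad (p,f_0)=(29,203),\qquad\text{or}\qquad p\equiv3\ (\mathrm{mod}\ 4),\ \ f_0=p(p-1)/2 .
\]
In each of these cases $2f_0$ is not admissible, so $f$ is odd and $-1\in\SL(2,p)$ acts trivially on $\Phi$. By Cases (I) and (II), the orbits of $\SL(2,p)$ on $\Phi$ have length $f_0$ and a Borel subgroup is transitive on each. The number of these orbits is odd, divides $p-1$ and is prime to $f_0$. The odd part of $p-1$ divides $f_0$, so $f=f_0$. The scalar matrices in $\GL(2,p)$ now centralise a non-regular primitive group, so they act trivially. Finally, $3\mid p-1$ would make $3$ divide both $k$ and $f$. Thus $(*)$ holds.

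It remains to deduce (W) from $(*)$. Here $T=\PGL(3,p)$ and $|\aut(T):T|=2$. The stabiliser of two points of the plane induces on the two pencils of lines through them the full direct product of two Borel subgroups of $\PGL(2,p)$. It is therefore transitive on the product of the two corresponding blocks of cosets of $H$. As $T$ is $2$-transitive on points, (W) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solvable}]
Let $X\le\sym(\Omega)$ be transitive and $2$-closed of admissible degree $n$. Call one group \emph{smaller} than another if it has fewer non-abelian composition factors of order $t$, where $t$ is the largest order for which these numbers differ. Choose a transitive subgroup $Y\le X$ such that no transitive subgroup of $X$ is smaller, and suppose that $Y$ is not solvable.

Let $R$ be the solvable radical of $Y$, and let $T_1\times\dots\times T_l$ be a minimal normal subgroup of $Y/R$, with each $T_i$ non-abelian simple. Let $U_i$ be the last term of the derived series of the preimage of $T_i$. The groups $U_i$ are perfect, subnormal in $Y$, and form one conjugacy class.

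\begin{claim1}
The sets $\supp(U_i)$ are pairwise disjoint.
\end{claim1}
If $T_i$ fixes the point $x^R$ of $\Omega/R$, then $U_i$ induces a solvable group on $x^R$ by Lemma~\ref{lem:solv}, and so $U_i$ fixes $x$. Suppose that $U_1$ and $U_2$ both move $x$. Then $T_1$ and $T_2$ act non-trivially on the $(T_1\times T_2)$-orbit $O$ of $x^R$, and $|O|$ divides $n$. If $T_2$ were transitive on $O$, then $T_1$ would be semiregular and have square-free order, which is absurd. So $O$ splits into $a>1$ orbits of $T_2$ of length $b>1$, permuted transitively by $T_1$. As $ab\mid n$ and $T_1\cong T_2$, this contradicts Corollary~\ref{cor:coprime}.
\medskip

Put $U=U_1$, $U_0=U\cap R$, $T=U/U_0$ and $E=\supp(U)$. By Claim~1, $E$ is a block for $Y$ with stabiliser $N=N_Y(U)$.

\begin{claim2}
There is a group $\tilde U$ with $U\le\tilde U\le U^{(2)}$, normalised by $N$, and a subgroup $S\le\tilde U$ such that
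\begin{enumerate}[\rm (i)]
\item $S$ has the same orbits as $U$;
\item every $N$-conjugate of $S$ is a $\tilde U$-conjugate of $S$;
\item all non-abelian composition factors of $N_{\tilde U}(S)$ have order less than $|T|$.
\end{enumerate}
\end{claim2}
The group $N$ is transitive on $\bar E=E/U_0$. By Lemma~\ref{lem:solv}, $T$ fixes no point of $\bar E$. Its point stabilisers are $\aut(T)$-conjugates of one subgroup $H$, of index $m$ say. If they form $e$ classes under $T$, then $em$ divides $|\bar E|$, and hence $n$. We apply Proposition~\ref{prop:simple}.

In case (F), the equality $T=HN_T(P)$ remains true when $H$ is replaced by any $\aut(T)$-conjugate. So we may take $\tilde U=U$ and let $S$ be the preimage of the self-normalising subgroup $N_T(P)$.

In case (W) we have $e=1$, and in case (D) we have $e\le2$. In both cases there is a maximal subgroup $K\ge H$ such that $H$ is transitive on its cosets outside $K$. These are more than half of all the cosets, so $K$ is the only maximal subgroup containing $H$. Let $\Delta$ be the set of maximal subgroups of $T$ that contain the stabiliser of a point of $\bar E$. For $\delta\in\Delta$, let the \emph{fibre} $E_\delta$ consist of those $x\in E$ for which the stabiliser of $x^{U_0}$ in $T$ lies in $\delta$. The fibres partition $E$ and are permuted by $N$. If $x$ and $y$ lie in different fibres, then $\langle U_x,U_y\rangle U_0=U$. So Lemma~\ref{lem:indep} yields:
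\begin{equation}\label{eq:ind}
U_0\text{ is transitive on }x^{U_0}\times y^{U_0}\text{ whenever $x$ and $y$ lie in different fibres.}
\end{equation}

Let $\tilde U$ be the group of all elements of $U^{(2)}$ that agree on each fibre with some element of $U$. It contains $U$, is normalised by $N$, and acts on $\Delta$. The kernel of this action embeds in $\prod_\delta(U_\delta)^{E_\delta}$, so its non-abelian composition factors have order less than $|T|$. By \eqref{eq:ind}, a permutation of $E$ belongs to $\tilde U$ provided that it agrees on each fibre with an element of $U$ and preserves the $T$-orbits on $\bar E\times\bar E$. (All permutations here fix $\Omega\setminus E$ pointwise.)

Suppose that $e=1$. The $T$-orbits $O$ on $\bar E$ are then isomorphic $T$-sets. For any two of them, $O$ and $O'$, possibly equal, $T$ is transitive on the pairs in $O\times O'$ whose entries come from different fibres. Given $\sigma\in\sym(\Delta)$, choose elements $u_\delta\in U$ with $\delta^{u_\delta}=\delta^\sigma$. The permutation that agrees with $u_\delta$ on each $E_\delta$ lies in $\tilde U$, whatever the choices. In particular, $\tilde U^\Delta=\sym(\Delta)$. Let $S$ be the preimage of a regular cyclic subgroup of $\sym(\Delta)$. Taking $\sigma=1$ shows that $S$ induces $U_\delta$ on $E_\delta$, so (i) holds. Regular cyclic subgroups of $\sym(\Delta)$ are conjugate and have solvable normalisers, which gives (ii) and (iii).

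Suppose that $e=2$. Then we are in case (D), and $\Delta$ is the set of points and hyperplanes of the projective space. Identify each $T$-orbit on $\bar E$ with a set of classes of vectors or linear forms. In this way $\GL(d,q)$ acts on $\bar E$. Let $\gamma\in\GL(d,q)$. On the non-zero multiples of one vector or one form, $\gamma$ agrees with an element of $\SL(d,q)$. So for every $\delta$ there is $u_\delta\in U$ that agrees with $\gamma$ on $E_\delta/U_0$. Since $d\ge3$, the groups $\GL(d,q)$ and $\SL(d,q)$ have the same orbits on pairs whose entries are vectors or forms. Hence the permutation that agrees with $u_\delta$ on each $E_\delta$ lies in $\tilde U$, and it induces $\gamma$ on $\bar E$.

On the other hand, $\tilde U\le U^{(2)}$ preserves the set of points, the set of hyperplanes and the incidence between them. Thus $\PGL(d,q)\le\tilde U^\Delta\le\PGaL(d,q)$. Let $S$ be the preimage of a Singer subgroup of $\PGL(d,q)$. It contains $U_0$ and lifts of all elements of a Singer subgroup of $\GL(d,q)$. The latter is transitive on non-zero vectors and on non-zero forms, so (i) holds. The Singer subgroups of $\PGL(d,q)$ are conjugate, are permuted by $\aut(T)$, and have solvable normalisers in $\PGaL(d,q)$. This gives (ii) and (iii), and Claim~2 is proved.
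\medskip

The $Y$-conjugates $\tilde U_1,\dots,\tilde U_l$ of $\tilde U$ lie in $X$ and have disjoint supports. Let $M$ be their direct product, and choose a $Y$-conjugate $S_i\le\tilde U_i$ of $S$ for each $i$. Let $Y^*$ be the normaliser of $S_1\times\dots\times S_l$ in $MY$. By (ii) and the Frattini argument, $MY=MY^*$. By (i), $Y^*\cap M$ has the same orbits as $M$, so $Y^*$ is transitive.

The group $Y^*/(Y^*\cap M)$ is isomorphic to $Y/(Y\cap M)$, and $T$ is a composition factor of $Y\cap M$. By (iii), all non-abelian composition factors of $Y^*\cap M=\prod_iN_{\tilde U_i}(S_i)$ have order less than $|T|$. So $Y^*$ is smaller than $Y$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:v2}}\label{sec:proof}

Let $X\le\sym(\Omega)$ be transitive and $2$-closed of admissible degree $n$. We consider the transitive subgroups of $X$ of the form
\[
Y=B\rtimes(Z\times W),
\]
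where
\begin{itemize}
\item $B$ is abelian, $Z$ is cyclic of square-free order, and $W$ is solvable;
\item $|B|$, $|Z|$ and $|W|$ are pairwise coprime, and their prime divisors lie in $\pi(n)$.
\end{itemize}
Such subgroups exist. Indeed, Theorem~\ref{thm:solvable} provides a solvable transitive subgroup, and we may take for $W$ one of its Hall $\pi(n)$-subgroups, with $B=Z=1$.

Choose $Y$ with $|W|$ as small as possible, and put $L=Z\times W$. By Lemma~\ref{lem:cells} we may assume that $B$ is the direct product of its cells. For every $p\in\pi(|B|)$ the supports of the cells of order $p$ partition $\Omega$, and $L$ permutes these cells transitively. We say that a cell \emph{passes through} the points of its support.

\begin{lem}\label{lem:W1}
If $W=1$, then $Y$ contains a regular subgroup.
\end{lem}
\begin{proof}
For $p\in\pi(|B|)$, take a cell $A=\langle a\rangle$ of order $p$ and write $Z=N_Z(A)\times Z'$. Then $b_p=\prod_{z\in Z'}a^z$ has order $p$ and fixes no point, and $Z$ normalises $\langle b_p\rangle$. The elements $b_p$ and the group $Z$ generate a transitive group whose order divides $n$.
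\end{proof}

From now on we assume that $W\ne1$, and aim to contradict the choice of $Y$.

\begin{lem}\label{lem:Q}
We have $W=Q\rtimes W_0$, where $Q$ is a Sylow $q$-subgroup of $W$ that acts non-trivially on $\Omega/B$. Moreover, $q\mid p-1$ for some $p\in\pi(n)$.
\end{lem}
\begin{proof}
No proper subgroup of $W$ is transitive on $\Sigma=\Omega/BZ$; in particular, $|\Sigma|>1$. Take a minimal normal subgroup of $W^\Sigma$. It is a $q$-group for some prime $q$; let $Q$ be a Sylow $q$-subgroup of its preimage in $W$. By the Frattini argument $N_W(Q)$ is transitive on $\Sigma$, so $Q\lhd W$. A Hall $q'$-subgroup $W_0$ of $W$ is transitive on the $|\Sigma|/q$ orbits of $Q$. Hence $W=QW_0$.

Suppose that $q\nmid p-1$ for all $p\in\pi(n)$. If $a$ generates a cell $A$, then $N_Q(A)$ centralises $a$. The distinct $Q$-conjugates of $a$ thus have disjoint supports, and their product lies in $C_B(Q)$. So $C_B(Q)$ has the same orbits as $B$, and $C_B(Q)L$ is transitive. It has $Q$ as a normal subgroup, so $Q$ is abelian. Now $(C_B(Q)\times Q)\rtimes(Z\times W_0)$ contradicts the minimality of $|W|$.
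\end{proof}

Put $V=Z\times W_0$, so that $L=Q\rtimes V$. Since $n$ has no divisor of type (b), Lemma~\ref{lem:Q} implies that
\begin{equation}\label{eq:coprime}
\gcd(|V|,q(q-1))=1 .
\end{equation}
Our goal is to replace $Q$ by a group of order $q$ that centralises $V$.

By Hall's theorem, $L$ contains a Hall $\pi(|L|)$-subgroup of some point stabiliser of $Y$. The $L$-orbit $\Omega_0$ of that point meets every $B$-orbit exactly once. The orbits of $Q$ on $\Omega_0$ have length $q$; let $\Lambda$ be the set of these orbits. The group $V$ is transitive on $\Lambda$. For $\lambda\in\Lambda$, the stabiliser $V_\lambda$ acts on $\lambda$ as a subgroup of $\AGL(1,q)$, and hence trivially by \eqref{eq:coprime}. So we may identify $\Omega_0$ with $\Z_q\times\Lambda$ in such a way that
\[
(i,\lambda)^v=(i,\lambda^v),\qquad (i,\lambda)^g=(i+t_\lambda(g),\lambda)\qquad(v\in V,\ g\in Q).
\]
Here $t_\lambda:Q\to\Z_q$ is a surjective homomorphism, and $t_{\lambda^v}(g^v)=t_\lambda(g)$.

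Fix $\lambda_0\in\Lambda$. The group $V_{\lambda_0}$ acts coprimely on $Q$ and centralises $Q/\ker t_{\lambda_0}$. So there is $g_0\in C_Q(V_{\lambda_0})$ with $t_{\lambda_0}(g_0)=1$. For $\lambda=\lambda_0^v$ put $g_\lambda=g_0^v$. This is well defined, and
\[
t_\lambda(g_\lambda)=1,\qquad g_{\lambda^v}=(g_\lambda)^v .
\]
Let $z_0\in\sym(\Omega)$ act as $g_\lambda$ on the $BQ$-orbit containing $\Z_q\times\{\lambda\}$, for every $\lambda\in\Lambda$. Then $z_0$ centralises $V$ and maps $(i,\lambda)$ to $(i+1,\lambda)$.

\begin{lem}\label{lem:agree}
Let $A$ be a cell that passes through $(i,\lambda)$ and $(i',\lambda')$, and let $u\in V$ satisfy $\lambda^u=\lambda'$.
\begin{enumerate}[\rm (i)]
\item If $Q$ does not normalise $A$, then $i=i'$.
\item $u$ normalises $A$.
\item $a^{z_0}=a^{g_\lambda}=a^{g_{\lambda'}}$ for all $a\in A$. In particular, $z_0$ permutes the cells.
\end{enumerate}
\end{lem}
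\begin{proof}
Put $c=g_{\lambda'}g_\lambda^{-1}=(g_\lambda)^ug_\lambda^{-1}\in Q$. If $Q$ normalises $A$, then $A$ also passes through $(i,\lambda')=(i,\lambda)^u$, so both $u$ and $c$ normalise $A$.

Suppose that $Q$ does not normalise $A$. Then $N_Q(A)$ equals $Q_1=\ker t_\lambda$, so $N_L(A)$ normalises $Q_1$. Let $V_1=N_V(Q_1)$. By \eqref{eq:coprime}, $V_1$ centralises $Q/Q_1$, and thus $N_L(Q_1)/Q_1\cong\Z_q\times V_1$. As $N_L(A)/Q_1$ is a $q'$-group, $N_L(A)\le Q_1V_1$. The group $N_L(A)$ is transitive on $\Omega_0\cap\supp(A)$, so (i) follows. Now $u$ maps $(i,\lambda)$ to $(i',\lambda')$ and hence normalises $A$. Therefore $u\in V_1$, and $c\in Q_1$ normalises $A$ as well.

In both cases $c=u^{-1}\cdot g_\lambda ug_\lambda^{-1}$ is a product of two $q'$-elements normalising $A$. Since $\aut(A)$ is abelian and $c$ is a $q$-element, $c$ centralises $A$. Thus $a^{g_\lambda}=a^{g_{\lambda'}}$. On every $B$-orbit in $\supp(A)$ the permutation $z_0$ coincides with one of these elements $g_{\lambda'}$, and (iii) follows.
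\end{proof}

We use the following observation to check membership in $X$.

\begin{lem}\label{lem:test}
Let $w\in\sym(\Omega)$ permute the cells, fix two points $\alpha$ and $\beta$, and centralise every cell that passes through both. Then $w$ agrees with an element of $B$ on every pair in $\alpha^B\times\beta^B$.
\end{lem}
\begin{proof}
Write $x\in\alpha^B$ as $\alpha^a$, where $a$ lies in the product of the cells through $\alpha$. Each of these cells is normalised by $w$. Then $x^w=x^b$, where $b=a^{-1}a^w$ lies in the product of the cells through $\alpha$ that miss $\beta$. So $b$ fixes $\beta^B$ pointwise. In the same way, for $y\in\beta^B$ we find $b'\in B$ that fixes $\alpha^B$ pointwise and satisfies $y^w=y^{b'}$. Now take $bb'$.
\end{proof}

\begin{lem}\label{lem:z0}
$z_0\in X$.
\end{lem}
\begin{proof}
Let $\alpha=(i,\lambda)$ and $\beta=(i',\lambda')$, and choose $u\in V$ with $\lambda^u=\lambda'$. Let $\cC$ be the set of those $h\in Q$ for which $z_0h^{-1}$ centralises every cell through both $\alpha$ and $\beta$. By Lemma~\ref{lem:agree}, $\cC$ contains $g_\lambda$ and $g_{\lambda'}$, and it is a coset of a subgroup of $Q$. Also $\cC^u=\cC$, because $u$ normalises these cells and commutes with $z_0$.

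It suffices to find $h\in\cC$ with $t_\lambda(h)=t_{\lambda'}(h)=1$. For then Lemma~\ref{lem:test} applies to $z_0h^{-1}$, and shows that $z_0$ agrees with an element of $Y$ on every pair in $\alpha^B\times\beta^B$. As $\alpha$ and $\beta$ are arbitrary, this gives $z_0\in Y^{(2)}\le X$.

The image of $\cC$ under $(t_\lambda,t_{\lambda'})$ is an affine subspace of $\Z_q^2$. It contains a point with first coordinate $1$ and a point with second coordinate $1$. We are done if it is a single point or the whole plane, so let it be a line. Its two projections coincide, since $t_{\lambda'}(h^u)=t_\lambda(h)$. Hence it is the graph of some $\varphi\in\AGL(1,q)$, and
\[
t_\lambda(h^{u^{-1}})=t_{\lambda'}(h)=\varphi(t_\lambda(h))\qquad(h\in\cC).
\]
By iteration, the order of $\varphi$ divides that of $u$. So $\varphi=1$ by \eqref{eq:coprime}, and $h=g_\lambda$ is as required.
\end{proof}

It remains to correct the order of $z_0$. The permutation $z_0^q$ fixes $\Omega_0$ pointwise, so it normalises every cell. On a cell of order $p$ normalised by $Q$, the permutation $z_0$ induces an automorphism of $q$-power order. As $n$ has no divisor of type (a), we have $q^2\nmid p-1$, and so $z_0^q$ centralises this cell.

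Let $\Omega^i$ be the union of the $B$-orbits that meet $\{i\}\times\Lambda$. Let $w$ act as $z_0^q$ on $\Omega^0$ and as the identity elsewhere. By Lemma~\ref{lem:agree}(i), every cell either is normalised by $Q$ or has its support inside one set $\Omega^i$. Hence $w$ normalises all cells and centralises those normalised by $Q$. On a pair of points inside $\Omega^0$ it agrees with $z_0^q\in X$, and on a pair outside $\Omega^0$ it agrees with the identity. On a mixed pair it agrees with an element of $B$, by Lemma~\ref{lem:test}. Thus $w\in X$. Moreover, $w$ centralises $V$, since $V$ preserves $\Omega^0$.

Put $z=z_0w^{-1}$. This element of $X$ normalises $B$, centralises $V$ and maps $(i,\lambda)$ to $(i+1,\lambda)$. It permutes $\Omega^0,\dots,\Omega^{q-1}$ cyclically. In $q$ steps every point enters $\Omega^0$ exactly once, and there $z_0^{-q}$ is applied, so $z^q=1$. Therefore
\[
B\rtimes\big((Z\times\langle z\rangle)\times W_0\big)
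\]
is a transitive subgroup of $X$ of the form considered, with $|W_0|<|W|$. This contradiction shows that $W=1$. By Lemma~\ref{lem:W1}, the proof of Theorem~\ref{thm:v2} is complete, and with it the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:di}. \qed
\medskip

Once a solvable transitive subgroup is given, only the types (a) and (b) play a role in this section. The proof of Theorem~\ref{thm:solvable}, on the other hand, uses all five types. It would be interesting to know its exact range.

\begin{question}
For which square-free $n$ does every transitive $2$-closed group of degree $n$ contain a solvable transitive subgroup?
\end{question}

\end{document}
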